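\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,url,hyperref}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\ep}{\epsilon}
\newcommand{\val}{\mathsf{Val}}
\newcommand{\appeal}{\mathsf{Appeal}}
\newcommand{\pos}{\mathsf{pos}}
\newcommand{\dist}{\mathsf{dist}}

\title{The Complexity of Random-Edge and Random Policy Iteration\\ for Deterministic Markov Decision Processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the worst-case expected number of steps of the Random-Edge pivoting rule on deterministic discounted Markov Decision Processes with $N$ states and polynomially many actions is $2^{\tilde\Theta(\sqrt N)}$. The lower bound, $2^{\Omega(\sqrt N)}$, needs only two actions per state. It holds also for the random Policy Iteration algorithm of Mansour and Singh, with any switching probability. The upper bound is $m^{O(\sqrt N)}$ for $m$ actions, whatever the rewards and the discount factor. Our construction also raises the exponent in the lower bound for Random-Edge on general linear programs from $1/4$ to $1/2$.
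\end{abstract}

\tableofcontents

\section{Introduction}

A {\em deterministic Markov Decision Process (DMDP)} is a directed graph with a reward on each edge. An agent walks on the graph forever and wants to maximize the discounted sum of the rewards that it collects. The vertices are called states and the edges are called actions, and a {\em policy} selects one action at every state. DMDPs are the special case of Markov Decision Processes (MDPs) with no random transitions; see \cite{Puterman} for background. They generalize acyclic shortest path problems, and when the discount factor approaches 1 they capture the maximum mean cycle problem.

The standard method for finding an optimal policy is {\em Policy Iteration} (PI) \cite{Howard}. It evaluates the current policy, finds the actions that improve on it, switches to some of them, and repeats. Howard's rule switches every state that has an improving action. The rules that switch one state at a time are pivoting rules for the Simplex algorithm on the Linear Program (LP) of the MDP. Among them, Dantzig's rule takes the action with the largest reduced cost. The two simplest randomized rules are {\em Random-Edge}, which takes a uniformly random improving action, and the {\em Random PI} of Mansour and Singh \cite{MS99}, which switches a random subset of the improvable states.

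On general MDPs none of these rules is polynomial. Building on work of Friedmann on parity games \cite{Fri09}, Fearnley proved an exponential lower bound for Howard's rule \cite{Fea10}; for Dantzig's rule see \cite{DM23}. Friedmann, Hansen and Zwick \cite{FHZ11} constructed MDPs with $m$ actions on which Random-Edge needs $2^{\tilde\Omega(m^{1/4})}$ steps. To our knowledge, $1/4$ is still the best exponent known for Random-Edge on any family of LPs. Friedmann's thesis \cite{Fri11} derives a subexponential lower bound for Random PI from constructions of the same kind. Stronger lower bounds for Random-Edge, up to $2^{\Omega(\sqrt{d\log d})}$ in dimension $d$, are known on abstract cubes, which need not come from LPs \cite{MS06,HZ16}. The known upper bounds for both randomized rules are exponential \cite{MS99,GK07,HPZ14}.

Deterministic MDPs behave differently. Post and Ye proved that Dantzig's rule is strongly polynomial on them, for every discount factor \cite{PY15} (see also \cite{HKZ14}). Howard's rule remained open until Zhong and Ye recently showed that it needs $2^{\Omega(N)}$ iterations on DMDPs with $N$ states \cite{ZY26}. Their analysis follows a fixed sequence of simultaneous switches. Qiao, Xu, Wang and Yao then showed that simultaneous switches can be restricted so as to recover a strongly polynomial bound \cite{QXWY26}.

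For the two randomized rules the deterministic case has remained open in both directions. There were reasons to expect a polynomial bound, at least for Random-Edge. It makes no simultaneous switches, and it solves shortest path problems in expected polynomial time, although the Random-Facet rule does not \cite{FHZ14}. Indeed, Friedmann, Hansen and Zwick describe the stochastic transitions as essential for their Random-Edge lower bound \cite{FHZ14}. On the other hand, the upper bounds for DMDPs that apply to these rules, and that do not depend on the numerical data, are exponential \cite{HPZ14,Goenka}.

\subsection{Our Results}

We determine the complexity of Random-Edge on DMDPs, up to a logarithmic factor in the exponent. It is superpolynomial but subexponential.

Our main result is the lower bound (Theorem~\ref{thm:lower}). We construct DMDPs with $N$ states and at most two actions per state on which Random-Edge makes $2^{\Omega(\sqrt N)}$ steps with probability $1-2^{-\Omega(\sqrt N)}$. On the same instances, the same bound holds if every improvable state is switched independently with probability $p$, for every $p\in(0,1]$. The case $p=1/2$ is Random PI. Thus neither stochastic transitions nor synchronized switches are needed for superpolynomial behavior. The LPs of our instances have at most two nonzero entries per column, and they improve the exponent of \cite{FHZ11} from $1/4$ to $1/2$ (Corollary~\ref{cor:lp}).

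We then show that the exponent $1/2$ is optimal for DMDPs (Theorem~\ref{thm:upper}). On every DMDP with $N$ states and $m$ actions, Random-Edge makes $m^{O(\sqrt N)}$ steps in expectation. For DMDPs with two actions per state, the worst-case complexity of Random-Edge therefore lies between $2^{\Omega(\sqrt N)}$ and $2^{O(\sqrt N\log N)}$, which separates it from both Dantzig's rule and Howard's rule. The upper bound extends to small switching probabilities $p$. For constant $p$ we prove only the lower bound.

\subsection{Outline of proof techniques}

The lower bound simulates a counter whose premature increments are held back by delay gadgets, as in \cite{Fri09,Fea10,FHZ11}. The rewards lie on widely separated scales, so that comparisons tolerate lower-order errors, as in the robust counter of Christ and Yannakakis \cite{CY23}. As in \cite{ZY26}, the counter is stored on two long cycles that repeatedly overtake each other. Each of them runs through a subgraph that we call a {\em ring}. While one ring holds the number $k$, the other is erased and then rewritten with $k+1$. Our delay gadget is a long path whose states can join it only one after another, but can leave it in any order. It plays the role of the long cycles of \cite{FHZ11}.

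Two difficulties arise when the transitions are deterministic and the switches are random. The first is that the new number must be written faster than a delay path can close, although it is written on delay paths of the same length. We therefore give each path a second mode, in which its states join it in parallel, and we let the other ring control the mode.

The second difficulty is erasing. All states of a selected cycle have nearly the same value. As soon as one of them leaves the cycle, all the others inherit its new value, and they may lose their own reason to leave. A single attempt to break the cycle in many places can thus fail with noticeable probability, whereas the counter must survive exponentially many erasures. We add to each ring a {\em guard} that makes linearly many independent attempts, each taking constant expected time.

For the upper bound, we record every $\sqrt N$-th state on the walk that the policy induces from a given state. There are only $N^{O(\sqrt N)}$ such records. Among walks with the same record the value is a sum over short segments, so substantial progress can be made by replacing one segment. Random-Edge makes this progress with probability $m^{-O(\sqrt N)}$. A reduced cost argument, in the spirit of \cite{Ye11,PY15}, shows that this happens only polynomially often for each record.

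\medskip
\noindent{\bf Organization of the paper.}
Section~\ref{sec:prelim} defines the model and the algorithms. Section~\ref{sec:lower} proves the lower bound and Section~\ref{sec:upper} the upper bound; they can be read independently. Section~\ref{sec:simplex} restates the results for the Simplex algorithm, and Section~\ref{sec:conclusion} lists open problems.

\section{Preliminaries}\label{sec:prelim}

A DMDP is a directed multigraph with $N$ states and $m$ actions, a reward $r(e)\in\mathbb R$ for each action $e$, and a discount factor $\gamma\in(0,1)$. Every state has at least one outgoing action. A {\em policy} $\pi$ selects an outgoing action $\pi(s)$ at each state $s$. Following $\pi$ from $s$ gives an infinite walk $e_0,e_1,\ldots$ that ends in a cycle. The {\em value} of $s$, and the {\em appeal} of an action $e$ that leads to a state $s'$, are
$$\val^\pi(s)=\sum_{j\ge0}\gamma^j r(e_j),\qquad \appeal^\pi(e)=r(e)+\gamma\,\val^\pi(s').$$
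An action out of $s$ is {\em improving} if its appeal exceeds $\val^\pi(s)$, and $s$ is {\em switchable} if it has an improving action. We use three standard facts \cite[Chapter 6]{Puterman}.
\begin{enumerate}[label=(F\arabic*)]
\item If $\pi'$ is obtained from $\pi$ by switching some states to improving actions, then $\val^{\pi'}(s)\ge\appeal^\pi(\pi'(s))\ge\val^\pi(s)$ for every $s$.
\item If no action selected by $\pi^*$ is improving for $\pi$, then $\val^\pi(s)\ge\val^{\pi^*}(s)$ for every $s$.
\item There is an {\em optimal} policy, whose value at every state $s$ is at least the discounted reward of every infinite walk from $s$.
\end{enumerate}

In each iteration, {\em Random-Edge} switches to one improving action, chosen uniformly at random. For DMDPs with at most two actions per state and for $p\in(0,1]$, the rule $\mathrm{RPI}_p$ switches each switchable state independently with probability $p$. Draws in which no state switches are not counted as iterations. Thus $\mathrm{RPI}_{1/2}$ is Random PI, and $\mathrm{RPI}_1$ is Howard's rule. All rules stop when no state is switchable.

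\paragraph{Clocks.}
With at most two actions per state, these rules have a common description. Each state has its own independent {\em clock}. For $\mathrm{RPI}_p$, it ticks at each of the times $p,2p,3p,\ldots$ independently with probability $p$. For Random-Edge, it is a Poisson process of rate 1. A state switches when its clock ticks, provided that it was switchable just before. The sequence of distinct policies then has the distribution prescribed by the rule. The policy {\em at time $t$} is the policy after the switches made at time $t$.

A {\em sweep} of distinct states $v_1,\ldots,v_d$ from time $t$ waits for the first tick of $v_1$ after $t$, then for the first later tick of $v_2$, and so on. Its finishing time is nondecreasing in $t$. If $t$ is a stopping time (and a multiple of $p$, in the case of $\mathrm{RPI}_p$), then the duration $\Sigma_d$ of the sweep is a sum of $d$ independent, identically distributed {\em gaps}. For $x<1$, a gap $\xi$ satisfies $\mathbb E[e^{x\xi}]\le 1/(1-x)$. This is an equality for Poisson clocks, and for $\mathrm{RPI}_p$ the expectation is $p/(e^{-xp}-1+p)$, where $e^{-xp}\ge1-xp$. Markov's inequality with $x=1/2$ and $x=-1$ gives, for all our rules,
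\begin{equation}\label{eq:tails}
\Pr[\Sigma_d>y]\le 2^d e^{-y/2},\qquad \Pr[\Sigma_d\le y]\le 2^{-d}e^{y}.
\end{equation}

\section{A lower bound for Random-Edge and Random PI}\label{sec:lower}

We construct a DMDP with $O(n^2)$ states on which all these rules count from 1 to $2^n$. Section~\ref{sec:construction} gives the construction and its intended behavior. Section~\ref{sec:props} proves the facts that we need about values and clocks. Section~\ref{sec:main} analyzes one increment and derives the theorem.

\subsection{Construction}\label{sec:construction}

Let $n$ be sufficiently large, and set
$$\rho=4n,\quad \ell=600\rho,\quad w=240\rho,\quad L=13\rho,\quad P=2\ell n+3\rho(w+1),\quad \Lambda=2P+L,\quad M=4\Lambda.$$
A {\em gate} is a state with two actions, called {\em forward} and {\em exit}. It is {\em closed} if it selects forward, and {\em open} if it selects exit. A {\em line} is a sequence of gates in which each forward action, except the last, leads to the next gate. Its first gate is the {\em head} and its last gate is the {\em tail}. A line is {\em fully open} if all its gates are open.

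\paragraph{Rings.}
There are two identical rings, $R_0$ and $R_1$. A ring consists of layers $1,\ldots,n$, followed by a guard.
\begin{itemize}
\item Layer $i$ has a {\em branch} $(i,a,c)$ for all $a,c\in\{0,1\}$, except that in layer 1 only $c=1$ occurs. A branch consists of two lines of $\ell$ gates each, placed one after the other. We call them its first and second {\em chain}.
\item Layer $i$ starts at a state $s_i$, with actions to two states $s_{i,0}$ and $s_{i,1}$. The state $s_{i,a}$ has an action to the first gate of each branch $(i,a,c)$. The last forward action of each branch leads to $s_{i+1}$, or to the head of the guard if $i=n$.
\item The {\em guard} is a line whose last forward action leads to $s_1$. From head to tail it consists of block $3\rho$, stopper $3\rho$, \ldots, block 2, stopper 2, block 1, stopper 1. A {\em block} has $w$ gates, and a {\em stopper} is a single gate.
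\end{itemize}
We call the gates of a ring {\em links}. The {\em position} $\pos(v)\in\{1,\ldots,P\}$ of a link $v$ is the number of links on a path in the ring from $s_1$ to $v$, including $v$.

\paragraph{The counter.}
A cycle inside a ring is called a {\em ring cycle}. It has length $Q=2n+P$ and uses one branch $(i,a_i,c_i)$ in each layer. We call $z=(a_i,c_i)_{i=1}^n$ its {\em configuration}, and $\sum_i(a_i+c_i)2^{i-1}$ its {\em weight}. The {\em successor} of $z$ is given by the usual carry-save increment:
$$a_i'=a_i\oplus c_i,\qquad c_1'=1,\qquad c_i'=a_{i-1}c_{i-1}\quad(i\ge2).$$
If the weight of $z$ is less than $2^n$, then $a_nc_n=0$. The identity $a+c=(a\oplus c)+2ac$ then shows that the successor has weight exactly one more. Let $z_1$ be the configuration of weight 1, and let $z_{k+1}$ be the successor of $z_k$. For $1\le k\le 2^n$, let $Z_k$ be the cycle with configuration $z_k$ in the ring $R_{k\bmod 2}$. It has weight $k$.

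The first chain of a branch $(i,a,c)$ {\em agrees} with $z$ if $a=a_i$. The second chain agrees with $z$ if $c=c_i$. So $z$ uses a branch exactly when both of its chains agree with $z$.

Each chain has a nonempty set of at most four {\em inputs}, which are branches of the other ring. For the first chain of $(i,a,c)$, they are the branches $(i,a^*,c^*)$ with $a^*\oplus c^*=a$. For the second chain, they are the branches $(i-1,a^*,c^*)$ with $a^*c^*=c$ if $i\ge2$, and both branches of layer 1 if $i=1$. Hence
\begin{equation}\label{eq:inputs}
\text{a chain agrees with the successor of $z$ if and only if $z$ uses one of its inputs.}
\end{equation}
The inputs of the guard are both branches of layer 1 of the other ring.

\paragraph{Auxiliary states.}
Each ring has the following additional states.
\begin{itemize}
\item A {\em control line} $q_1,\ldots,q_L$, with head $q_1$.
\item For each chain and for the guard, a {\em write line} $u_1,\ldots,u_{60\rho}$ with head $u_1$, and a {\em collector}. The collector is a root with actions to two children, each of which has two actions. These four actions lead to the first links of the inputs, and reach each input at least once.
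\item For each link, a {\em selector} with two actions, {\em erase} and {\em write}.
\end{itemize}
Each link has a {\em tap} in the control line of its own ring. The tap of stopper $j$ is $q_{7\rho+2-2j}$. The tap of the links in block $j$ is $q_{7\rho+1-2j}$. The tap of all links in chains is $q_1$. Finally there is one {\em hub}, with two actions that lead to the states $s_1$ of the two rings. In total there are $N=O(n^2)$ states, each with at most two actions.

\paragraph{Rewards.}
The table gives the remaining actions and their {\em costs}. All other actions have cost 0.
\begin{center}
\begin{tabular}{llll}
state & action & leads to & cost\\ \hline
link $v$ & exit & the selector of $v$ & $0$\\
selector of $v$ & erase & the tap of $v$ & $P+\pos(v)$\\
selector of $v$ & write & the head of the write line of $v$'s chain or guard & $P-\pos(v)$\\
$q_j$ & exit & the hub & $M+\Lambda+j$\\
$q_L$ & forward & $s_1$ of the other ring & $M$\\
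$u_j$ & exit & $q_1$ of the same ring & $\Lambda+j$\\
$u_{60\rho}$ & forward & the root of its collector & $M$
\end{tabular}
\end{center}
All costs are integers in $[0,2M]$. The action from $s_{i,a}$ to the branch $(i,a,c)$ has a {\em bonus} $\ep(a+c)2^{i-1}$, and no other action has a bonus. The reward of an action is its bonus minus its cost. We set
$$\ep=\frac{2^{-n}}{40N},\qquad \eta=\frac{\ep}{4MN^2},\qquad \gamma=1-\eta.$$

\paragraph{Starting policy.}
The policy $\pi_0$ selects the cycle $Z_1$. All gates outside $Z_1$ are open, all selectors select erase, and the hub selects the ring $R_1$. The remaining choices are arbitrary. Every walk under $\pi_0$ ends in $Z_1$.

\begin{defin}
A chain is {\em erased} if it is fully open and all its selectors select erase. It is {\em protected at time $t$, with age at most $A$}, if it was erased at some time $\tau\in[t-A,t]$ and the head of its write line is open throughout $[\tau,t]$.
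\end{defin}

\paragraph{Invariant.}
Let $X$ be the ring of $Z_k$ and let $Y$ be the other ring. We will show that the following {\em invariant for $k$} holds when $Z_k$ first appears.
\begin{enumerate}[label=(I\arabic*)]
\item The policy contains $Z_k$, and no other cycle except possibly $Z_{k-1}$.
\item The control line and all write lines of $Y$ are fully open.
\item Each chain of $X$ that disagrees with $z_k$ is protected with age at most $131\rho$, and its write line is fully open.
\item Each chain of $Y$ that disagrees with $z_{k-1}$ is protected with age at most $262\rho$.
\end{enumerate}
For $k=1$ there is no cycle $Z_0$, and every chain is considered to disagree with $z_0$. The invariant for 1 then holds at time 0.

\paragraph{Phases.}
The passage from $k$ to $k+1$ has five parts.
\begin{enumerate}
\setcounter{enumi}{-1}
\item The hub turns to $X$, and the control and write lines of $X$ open.
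\item The selectors of $Y$ turn to erase, and the control line of $Y$ closes from tail to head.
\item Many links open in some block of the guard of $Y$. This cuts the ring $Y$ for a long time.
\item All chains of $Y$ are erased.
\item The guard of $Y$ and the chains that agree with $z_{k+1}$ close quickly, and $Z_{k+1}$ appears.
\end{enumerate}

\subsection{Propositions}\label{sec:props}

We first replace values by combinatorial quantities. Consider a policy all of whose cycles are ring cycles. The {\em walk of an action} $e$ takes $e$ and then follows the policy. Let $W(e)$ be the weight of the cycle in which this walk ends, and let $C(e)$ be its total undiscounted cost. The {\em grade} of $e$ is the pair $(W(e),-C(e))$, and grades are ordered lexicographically. For a state, these quantities are those of its selected action.

\begin{proposition}\label{prop:grades}
In every policy reached from $\pi_0$ by improving switches, all cycles are ring cycles. Moreover:
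\begin{enumerate}[(a)]
\item A higher grade implies a strictly higher appeal, even if the two grades are taken under different reached policies. In particular, grades never decrease.
\item Suppose that all states of a ring cycle $Z$ select their actions on $Z$, except for one state $v$. Then $v$ is switchable if the weight of $Z$ is greater than $W(v)$, and is not switchable if it is less than $W(v)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K=\ep/(1-\gamma^Q)$. Since $\eta\le1-\gamma^Q\le N\eta$, we have $4MN\le K\le\ep/\eta$. We claim that if all cycles of $\pi$ are ring cycles, then
\begin{equation}\label{eq:approx}
\bigl|\appeal^\pi(e)-\bigl(K\,W(e)-C(e)\bigr)\bigr|\le\tfrac14 .
\end{equation}
The walk of $e$ consists of a prefix of at most $N$ actions and a periodic part of cost 0. In particular $0\le C(e)\le2MN$. The periodic part contributes between $\gamma^{2N}KW(e)$ and $KW(e)$. Since $W(e)\le2^{n+1}$, these differ by at most $2N\eta K2^{n+1}\le4N\ep2^n=1/10$. The bonuses in the prefix contribute at most $N\ep2^n=1/40$. Discounting changes the cost of the prefix by at most $N\eta\cdot2MN=\ep/2$. This proves (\ref{eq:approx}).

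In particular all values under $\pi_0$ are at least $-2MN-1$, and by (F1) this remains true later. A cycle that is not a ring cycle enters a control line or a write line, and every action leaving such a line has cost at least 1. One turn of such a cycle has discounted reward at most $-\gamma^N+1/40\le-1/2$. If it were selected, its states would have value at most $-1/(2N\eta)=-2MN/\ep<-2MN-1$. So it is never selected.

A higher grade makes $KW-C$ larger by at least 1. Hence (a) follows from (\ref{eq:approx}) and (F1). For (b), let $e$ be the action of $v$ on $Z$, and let $V$ be the discounted reward of going around $Z$ forever from $v$. Then $\appeal^\pi(e)-\val^\pi(v)=(1-\gamma^Q)(V-\val^\pi(v))$. By the estimate above, $V$ is within $1/4$ of $K$ times the weight of $Z$. Comparing with (\ref{eq:approx}) for $\val^\pi(v)$ gives (b).
\end{proof}

We next describe what we need from the clocks. For a gate $u$ of a chain, control line or write line, let $S_t(u)$ be the finishing time of the sweep from time $t$ that runs backwards from the tail of that line to $u$. Let $H=131\rho\cdot2^n$.

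\begin{proposition}\label{prop:timing}
With probability at least $1-2^{-n}$, the following hold for all $t\in[0,H]$.
\begin{enumerate}[label=(T\arabic*)]
\item Every clock ticks in $(t,t+\rho]$.
\item If $u$ is the $d$-th gate from the tail of a chain, control line or write line, then $d/2-\rho<S_t(u)-t\le2d+\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\delta\in(1/2,1]$, a multiple of $p$ in the case of $\mathrm{RPI}_p$. Consider the sweeps in (T2) and the sweeps of a single state, started at the multiples of $\delta$ in $[0,H+1]$. There are $O(HN)$ of them. By (\ref{eq:tails}), such a sweep of $d$ states has duration outside $(d/2-\rho+1,\,2d+\rho-3]$ with probability $O(e^{-\rho/2})$. The total failure probability is $O(HNe^{-2n})\le2^{-n}$. Every $t\in[0,H]$ lies between two starting times that are within 1 of it, and finishing times are monotone. This gives (T2), and the case $d=1$ gives (T1).
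\end{proof}

The next proposition says that lines close slowly.

\begin{proposition}\label{prop:slow}
Assume (T2), and consider times in $[0,H]$.
\begin{enumerate}[(a)]
\item If a control line or write line is fully open at time $t$, then each of its gates $u$ is open throughout $[t,S_t(u))$. In particular, the head of such a write line is open throughout $[t,t+29\rho]$.
\item If a chain is protected with age at most $299\rho$, then its head is open.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) All exits of the line lead to the same state, and their costs increase towards the tail. If two consecutive gates are open, the forward action of the first therefore has a lower grade than its exit, so the first gate is not switchable. Thus a gate closes for the first time after $t$ only at a tick that comes strictly after the next gate has closed. The claim follows by induction from the tail. For the head of a write line, (T2) gives $S_t(u_1)>t+29\rho$.

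(b) While the head of its write line is open, both actions of the selector of a chain link $v$ lead to $q_1$. The erase action gets there at cost $P+\pos(v)$, and the write action at the larger cost $P-\pos(v)+\Lambda+1$. So all selectors of the chain have selected erase since the time $\tau$ at which it was erased. During this period the exits of the chain lead to $q_1$, at costs that increase towards the tail. The argument of (a) applies, and the sweep of the chain finishes after time $\tau+\ell/2-\rho=\tau+299\rho$.
\end{proof}

Finally, we define the event on which the guard cuts a ring. It depends only on the clocks. Fix a ring and a time $t$. For $1\le j\le3\rho$, let
$$\alpha_j=S_t(q_{7\rho+2-2j}),\qquad \beta_j=S_t(q_{7\rho+1-2j}).$$
These are the times at which the sweep of the control line passes the taps of stopper $j$ and of block $j$. Let $\beta_j'$ be the first tick of stopper $j$ after $\beta_j$. Let $O_j$ be the set of links of block $j$ that tick in $(\beta_j,\beta_j']$. We say that {\em attempt $j$ succeeds} if
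\begin{enumerate}[(i)]
\item stopper $j$ ticks in $(\alpha_j,\beta_j]$,
\item $|O_j|\ge w/2$, and
\item the sweep of $O_j$ from time $\beta_j'$, in order of decreasing position, lasts longer than $30\rho$.
\end{enumerate}
The time $t$ is {\em lucky} for the ring if some attempt succeeds.

\begin{proposition}\label{prop:lucky}
Let $t$ be a stopping time, which is a multiple of $p$ in the case of $\mathrm{RPI}_p$. The probability that $t$ is finite and not lucky for a given ring is at most $4^{-n}$.
\end{proposition}

\begin{proof}
Condition on the history up to $t$. Event (i) says that one gap is at most another independent gap, so it has probability at least $1/2$. After $\beta_j$, the stopper and the $w$ links of the block have independent, identically distributed gaps. If ties are broken at random, the rank of the stopper's gap is uniform. So (ii) has conditional probability at least $1/2$. Given the history up to $\beta_j'$ and (ii), event (iii) fails with probability at most $2^{-120\rho}e^{30\rho}\le1/2$, by (\ref{eq:tails}). Thus each attempt succeeds with probability at least $1/8$.

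Given the clocks of the control line, different attempts depend on disjoint sets of clocks, so they are conditionally independent. The conditional success probability of attempt $j$ is a function of $\beta_j-\alpha_j$ alone. These differences are distinct gaps of one sweep, and hence are independent. So all attempts fail with probability at most $(7/8)^{3\rho}=(7/8)^{12n}\le4^{-n}$.
\end{proof}

\subsection{Main theorem}\label{sec:main}

The analysis of one increment is now deterministic.

\begin{lemma}\label{lemma:increment}
Assume (T1) and (T2), and let $k<2^n$. Suppose that the invariant for $k$ holds at a time $t_k\le H-131\rho$ that is lucky for the ring $Y$. Then a cycle other than $Z_k$ and $Z_{k-1}$ appears by time $t_k+130\rho$. When this first happens, the invariant for $k+1$ holds.
\end{lemma}

\begin{proof}
Shift time so that $t_k=0$. Let $t^*>0$ be the first time at which the policy contains a cycle other than $Z_k$ and $Z_{k-1}$, or $131\rho$ if that is earlier. Since grades never decrease, $Z_k$ remains selected throughout $[0,t^*)$.

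During $[0,t^*)$, define the {\em distance} of an action $e$ to be $\dist(e)=C(e)$ if $W(e)=k$, and $\dist(e)=\infty$ otherwise. The distance of a state is that of its selected action. Proposition~\ref{prop:grades}(a), (F1) and (T1) give two rules.
\begin{enumerate}[label=(R\arabic*)]
\item Distances never increase. After a state ticks, its distance is at most the distance that either of its actions had just before.
\item Suppose that one action of a state has a strictly smaller distance than the other throughout $[t,t')$, where $t'\le t^*$. Then the state selects that action from its first tick in $(t,t']$ through time $t'$. In particular it does so throughout $[t+\rho,t']$.
\end{enumerate}
A walk can leave a ring only through a selector, and it then enters the control and write lines of that ring. It can leave the union of these lines only by an action of cost at least $M$. Therefore
\begin{equation}\label{eq:M}
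\begin{gathered}
\text{all states of the ring $Y$, all gates of control and write lines,}\\
\text{and all open links of $X$ have distance at least $M$.}
\end{gathered}
\end{equation}

\paragraph{Phase 0.}
The hub's action to $X$ has distance 0. So from time $\rho$ on the hub has distance 0, and in both rings the exit of $q_j$ has distance $M+\Lambda+j<2M$.

We use the following observation three times. Suppose that the exits of a line have distances that are below $2M$ and increase strictly towards the tail, while the forward action of the tail has distance at least $2M$. Then at every gate the exit has a smaller distance than the forward action. Indeed, the walk of the forward action takes either a later exit or the forward action of the tail.

By (\ref{eq:M}), the observation applies to the control line of $X$ from time $\rho$. By (R2), this line is fully open throughout $[2\rho,t^*]$. From time $2\rho$, the exit of $u_j$ in a write line of $X$ has distance $M+2\Lambda+1+j<2M$. The collector of that line leads into $Y$, so the observation applies again. Hence the write lines of $X$ are fully open throughout $[3\rho,t^*]$.

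Consider a chain of $X$ that disagrees with $z_k$. The head of its write line is open throughout $[0,29\rho]$, by (I3) and Proposition~\ref{prop:slow}(a), and also throughout $[3\rho,t^*]$. So the chain stays protected through time $t^*$, with age at most $262\rho$, and its head stays open by Proposition~\ref{prop:slow}(b). Thus $Z_k$ is the only possible cycle in $X$ throughout $[0,t^*]$. Also, by (\ref{eq:M}),
\begin{equation}\label{eq:signal}
\text{the first link of a branch of $X$ has distance $0$ if it is on $Z_k$, and at least $M$ otherwise.}
\end{equation}

By (I2) and Proposition~\ref{prop:slow}(a), the heads of all write lines of $Y$ are open throughout $[0,29\rho]$. By (I4), the chains of $Y$ that disagree with $z_{k-1}$ stay protected in this interval, with age at most $291\rho$. Their heads are open, so $Z_{k-1}$ is the only possible cycle in $Y$ throughout $[0,29\rho]$. It follows that $t^*>29\rho$.

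\paragraph{Phase 1.}
From now on all lines and links are those of $Y$. In the control line, the forward action of the tail has distance $M$, and every exit has a larger distance. By (I2), Proposition~\ref{prop:slow}(a) and (R2), each $q_j$ closes exactly at time $S_0(q_j)$. It then stays closed, with distance $M$. By (T2) and (T1), for every attempt $j$,
$$2\rho<\alpha_j<\beta_j<S_0(q_1)\le27\rho,\qquad \beta_j'\le28\rho.$$

Consider the selector of a link $v$ during $[\rho,29\rho]$. Its write action has distance $\dist(q_1)+\Lambda+1+P-\pos(v)$. Every tap has distance at most $\dist(q_1)+L$, whether or not $q_1$ has closed. So the erase action has distance at most $\dist(q_1)+L+P+\pos(v)$, which is smaller because $\Lambda=2P+L$. Hence all selectors select erase throughout $[2\rho,29\rho]$.

In this interval, call a link {\em lit} if its tap is closed. The exit of a lit link $v$ has distance $M+P+\pos(v)$, and the exit of any other link has distance greater than $M+2P$. By the order of the taps, if a link is lit then so are all links of larger position. This gives the following fact.
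\begin{itemize}
\item[($*$)] During $[2\rho,29\rho]$, if $v$ is lit and some guard link of larger position is open, then the exit of $v$ has a smaller distance than its forward action.
\end{itemize}
Indeed, the walk of the forward action cannot get past that guard link, so it takes the exit of a lit link of larger position than $v$.

\paragraph{Phase 2.}
Let $j$ be a successful attempt, and let $y$ be stopper $j$. During $[\alpha_j,\beta_j)$, it is the lit link of smallest position. So its exit has a smaller distance than the exit of every other link. We claim that in this interval $y$ is switchable if and only if it is closed.

The claim is clear if the walk of the forward action of $y$ takes the exit of another link of $Y$ before returning to $y$. Otherwise this walk returns to $y$ around a ring cycle, which must be $Z_{k-1}$ by the open chain heads found in Phase 0. If $y$ is closed, its distance is then infinite, so it is switchable. If $y$ is open, then $W(y)=k$, so it is not switchable by Proposition~\ref{prop:grades}(b). This proves the claim.

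By (i), $y$ is therefore open at time $\beta_j$. It does not tick again before $\beta_j'$, so it is open throughout $[\beta_j,\beta_j')$. Block $j$ is lit in this interval. By ($*$) and (R2), all links of $O_j$ are open at time $\beta_j'$.

List these links as $v_1,\ldots,v_d$, in order of decreasing position. By ($*$), until time $29\rho$ the link $v_{i+1}$ cannot close while $v_i$ is open. So $v_d$ cannot close in this period before the sweep in (iii) has finished. Hence $v_d$ is open throughout $[\beta_j',29\rho]$.

\paragraph{Phase 3.}
During $[28\rho,29\rho]$ all links are lit and the guard link $v_d$ is open. By ($*$) and (R2), every link of every chain is open at time $29\rho$. Thus all chains of $Y$ are erased at time $29\rho$.

\paragraph{Phase 4.}
Call the guard and the chains that agree with $z_{k+1}$ {\em wanted}, and likewise their links.

By (\ref{eq:inputs}) and (\ref{eq:signal}), the collector root of an unwanted chain has distance at least $M$. From time $\rho$ we have $\dist(q_1)\le M+\Lambda+1$. So the observation of Phase 0 applies to the write line of this chain, which is therefore fully open throughout $[2\rho,t^*]$. By Phase 3, the unwanted chains are protected throughout $[29\rho,t^*]$, with age at most $131\rho$. Their heads are open, so $Z_{k+1}$ is the only possible cycle in $Y$ in this interval.

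Suppose, for a contradiction, that $t^*>130\rho$. The guard and each wanted chain have an input on $Z_k$. By (R1), their collector roots have distance 0 from time $2\rho$. By (R1) and (T2), the heads of their write lines have distance $M$ from time $2\rho+121\rho=123\rho$. Put $D(x)=M+P-x$. Applying (R1) to the selectors and then to the links, we get
\begin{equation}\label{eq:wanted}
\dist(v)\le D(\pos(v))\quad\text{for every wanted link $v$, from time $125\rho$.}
\end{equation}
On the other hand, by (\ref{eq:M}), the exit of every link $v$ always has distance at least $D(\pos(v))$. We now apply (R2) repeatedly.
\begin{itemize}
\item Let $v$ be a link of $Z_{k+1}$ that is not the last link of a branch or of the guard. It is followed by a wanted link. By (\ref{eq:wanted}) its forward action has distance at most $D(\pos(v)+1)$, so $v$ is closed from time $126\rho$.
\item Let $x=2\ell i$ be the last position in layer $i$. From time $126\rho$, the first link of the branch of $Z_{k+1}$ in this layer has distance at most $D(x)$. Every other branch of the layer contains an open chain head, at a position less than $x$. So its first link has distance greater than $D(x)$. Hence the state $s_{i,a}$ on $Z_{k+1}$ selects its action on $Z_{k+1}$ from time $127\rho$, and $s_i$ does so from time $128\rho$.
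\item From time $128\rho$, the forward action of the last link of that branch has distance at most $D(x+1)$. So this link is closed from time $129\rho$.
\end{itemize}
From time $129\rho$, all states of $Z_{k+1}$ other than the tail of the guard select their actions on $Z_{k+1}$. By Proposition~\ref{prop:grades}(b) the tail is switchable, so $Z_{k+1}$ appears by time $130\rho$. This is a contradiction.

Thus $t^*\le130\rho$, and the new cycle at time $t^*$ is $Z_{k+1}$. We check the invariant for $k+1$, in which $X$ and $Y$ exchange roles. The only other possible cycle is $Z_k$, which gives (I1). Conditions (I2) and (I4) were shown in Phase 0, and (I3) was shown at the start of Phase 4.
\end{proof}

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$ there are a DMDP with $N=O(n^2)$ states and at most two actions per state, and a policy $\pi_0$, with the following property. Started at $\pi_0$, Random-Edge makes at least $2^n-1=2^{\Omega(\sqrt N)}$ iterations with probability at least $1-2^{1-n}$. The same holds for $\mathrm{RPI}_p$, for every $p\in(0,1]$. The rewards and the discount factor are rational numbers with $O(n)$ bits.
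\end{theorem}

\begin{proof}
Let $t_k$ be the first time at which $Z_k$ is selected, so that $t_1=0$. This is a stopping time. By Propositions~\ref{prop:timing} and~\ref{prop:lucky}, the following event has probability at least $1-2^{-n}-2^n4^{-n}$: conditions (T1) and (T2) hold, and every finite $t_k$ with $k<2^n$ is lucky for the ring $R_{(k+1)\bmod2}$. On this event, Lemma~\ref{lemma:increment} shows by induction that $t_k\le130\rho(k-1)$ and that the invariant for $k$ holds at $t_k$, for all $k\le2^n$. The policy changes at each of the distinct times $t_2,\ldots,t_{2^n}$. The bound on the number of bits is immediate from the definitions of $\ep$ and $\eta$.
\end{proof}

\section{A subexponential upper bound for Random-Edge}\label{sec:upper}

In this section we fix an arbitrary DMDP with $N$ states and $m$ actions, and an integer $b$ with $1\le b\le N$. We first sort the walks of policies into a small number of types. We then show that a walk that is not the best of its type can be improved substantially by at most $b$ switches.

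\subsection{Types and losses}

Follow a policy $\pi$ from a state $s$ until a state repeats. This gives actions $e_0,\ldots,e_{h-1}$ and states $s=v_0,\ldots,v_h$, where $v_h=v_g$ for some $0\le g<h\le N$. We call this the {\em lasso} of $s$. We have
\begin{equation}\label{eq:lasso}
\val^\pi(s)=\sum_{j<h}\omega_j\,r(e_j),\qquad\text{where }\ 
\omega_j=\begin{cases}\gamma^j & \text{if } j<g,\\ \gamma^j/(1-\gamma^{h-g}) & \text{if } j\ge g.\end{cases}
\end{equation}

\begin{defin}
The {\em markers} of the lasso are $g$, $h$, and the multiples of $b$ in $[0,h]$. Its {\em type} consists of $g$, $h$, and the states $v_j$ at all markers $j$.
\end{defin}

There are at most $N^2\cdot N^{N/b+1}\cdot N=N^{N/b+4}$ types. A type determines $s$ and the coefficients $\omega_j$. Consecutive markers differ by at most $b$.

Fix a type $\sigma$. A {\em $\sigma$-walk} is any walk of $h$ actions that visits the prescribed states at the markers; it may repeat states. Its {\em worth} is the sum in (\ref{eq:lasso}). This is the discounted reward of the infinite walk that takes its first $g$ actions once and then repeats the others forever.

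Let $\phi_j(v)$ be the maximum of $\sum_{j\le i<h}\omega_i r(e_i)$ over walks $e_j,\ldots,e_{h-1}$ from $v$ that respect all markers from $j$ on. We set $\phi_j(v)=-\infty$ if there is no such walk. Then $U_\sigma=\phi_0(s)$ is the largest worth of a $\sigma$-walk. If an action $e$ from $v$ to $v'$ occurs at index $j$ in some $\sigma$-walk, its {\em loss} at that index is
$$\lambda_\sigma(j,e)=\phi_j(v)-\omega_j r(e)-\phi_{j+1}(v')\ \ge0 .$$
The losses telescope, so the worth of every $\sigma$-walk equals
\begin{equation}\label{eq:loss}
U_\sigma-\sum_{j<h}\lambda_\sigma(j,e_j).
\end{equation}

\begin{lemma}\label{lemma:boost}
Suppose that the lasso of $s$ under $\pi$ has type $\sigma$ and contains an action of loss $\lambda$. Then some sequence of at most $b$ single improving switches leads from $\pi$ to a policy $\pi'$ with $\val^{\pi'}(s)\ge\val^\pi(s)+\lambda$.
\end{lemma}

\begin{proof}
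Let $j$ be the index of this action, and let $x\le j<y$ be consecutive markers. Replace $e_x,\ldots,e_{y-1}$ by the first $y-x$ actions of a walk that attains $\phi_x(v_x)$. The result is a $\sigma$-walk, and the new actions have loss 0. By (\ref{eq:loss}), its worth is at least $\val^\pi(s)+\lambda$.

Consider the DMDP that has only the actions selected by $\pi$ and these at most $b$ new actions. By (F3), it has a policy $\pi^*$ with $\val^{\pi^*}(s)\ge\val^\pi(s)+\lambda$. This policy differs from $\pi$ in at most $b$ states. Starting from $\pi$, switch to an improving action selected by $\pi^*$, as long as there is one. Each switch removes one disagreement with $\pi^*$, so there are at most $b$ switches. By (F2), the final policy is at least as good as $\pi^*$ at every state.
\end{proof}

\subsection{Main theorem}

\begin{theorem}\label{thm:upper}
Consider a PI rule with the following property, for some $\theta\in(0,1]$: whatever the history, each improving action is the only one switched in the next iteration with probability at least $\theta$. Then, from any starting policy and for every integer $b$ with $1\le b\le N$, the expected number of iterations is at most
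$$2m\,N^{N/b+7}\,\theta^{-b}.$$
In particular, Random-Edge makes at most $2m^{\sqrt N+2}N^{\sqrt N+7}=m^{O(\sqrt N)}$ iterations in expectation.
\end{theorem}

\begin{proof}
Fix a type $\sigma$ with starting state $s$, and a pair $(j,e)$ with $\lambda=\lambda_\sigma(j,e)>0$. Call an iteration a {\em visit} to $(\sigma,j,e)$ if, at its start, the lasso of $s$ has type $\sigma$, uses $e$ at index $j$, and has no action of loss greater than $\lambda$. By (\ref{eq:loss}), at the start of every visit,
\begin{equation}\label{eq:window}
U_\sigma-N\lambda\le\val(s)\le U_\sigma-\lambda .
\end{equation}

We cover the visits by disjoint {\em trials}. A trial begins with the first visit that is not yet covered, and lasts $b$ iterations or until the algorithm stops. It is {\em successful} if it raises the value of $s$ by at least $\lambda$. By Lemma~\ref{lemma:boost} and (F1), each trial is successful with probability at least $\theta^b$, given the history before it. By (\ref{eq:window}) and (F1), there are at most $N$ successful trials. So the expected number of trials is at most $N\theta^{-b}$, and the expected number of visits to $(\sigma,j,e)$ is at most $bN\theta^{-b}$.

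Now consider any iteration. Choose a state $s$ that it switches, and let $\sigma$ be the type of the lasso of $s$ at its start. If this lasso has an action of positive loss, the iteration is a visit to some $(\sigma,j,e)$. Otherwise the value of $s$ equals $U_\sigma$ before the iteration and exceeds $U_\sigma$ ever after. This happens at most once for each $\sigma$. There are at most $Nm$ pairs $(j,e)$ for each type. So the expected number of iterations is at most
$$N^{N/b+4}\bigl(1+Nm\cdot bN\theta^{-b}\bigr)\le2m\,N^{N/b+7}\theta^{-b}.$$
For Random-Edge, take $\theta=1/m$ and $b=\lceil\sqrt N\rceil$, and note that $N\le m$.
\end{proof}

\begin{corollary}\label{cor:smallp}
On DMDPs with at most two actions per state and for $p\le1/2$, the expected number of iterations of $\mathrm{RPI}_p$ is $2^{O(\sqrt N\log N+N\sqrt{p\log N})}$. For $p=O(\log N/N)$, its worst-case complexity is therefore $2^{\tilde\Theta(\sqrt N)}$.
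\end{corollary}

\begin{proof}
If $d$ states are switchable, a given one is the only one switched with probability $p(1-p)^{d-1}/(1-(1-p)^d)$. This is at least $(1-p)^N/N\ge4^{-pN}/N$. Apply Theorem~\ref{thm:upper} with this $\theta$ and with $b=\bigl\lceil\sqrt{N\log N/(\log N+2pN)}\bigr\rceil$. The lower bound is Theorem~\ref{thm:lower}.
\end{proof}

\section{Connections to the Simplex Algorithm}\label{sec:simplex}

The LP of a DMDP has one variable $x_e$ for each action:
\begin{align*}
\text{maximize }\ &\sum_e r(e)\,x_e\\
\text{subject to }\ &\sum_{e\text{ out of }s}x_e-\gamma\sum_{e\text{ into }s}x_e=1\quad\text{for every state }s,\qquad x\ge0 .
\end{align*}
This LP is bounded and nondegenerate, and its feasible bases are exactly the policies. The reduced cost of an action is its appeal minus the value of its state \cite{Ye11,PY15}. So the improving edges at a vertex correspond to the improving actions, and Random-Edge as defined in Section~\ref{sec:prelim} is the Simplex pivoting rule of the same name. Each column has at most two nonzero entries. If $d$ states have two actions and the others have one, the feasible region is combinatorially a $d$-dimensional cube. In our construction all but four states have two actions, so Theorem~\ref{thm:lower} gives the following.

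\begin{corollary}\label{cor:lp}
There are nondegenerate LPs on combinatorial $d$-cubes, with at most two nonzero entries in each column, on which the Simplex algorithm with the Random-Edge rule makes $2^{\Omega(\sqrt d)}$ pivots from a specified vertex, with probability $1-2^{-\Omega(\sqrt d)}$.
\end{corollary}

By Theorem~\ref{thm:upper}, a lower bound $2^{\Omega(d^c)}$ with $c>1/2$ cannot come from cubes of this form.

\section{Conclusion}\label{sec:conclusion}

On deterministic MDPs, three classical switching rules have three different worst-case complexities. Dantzig's rule is polynomial \cite{PY15}, Howard's rule is exponential \cite{ZY26}, and Random-Edge takes $2^{\tilde\Theta(\sqrt N)}$ steps when the number of actions is polynomial. Switching a random subset of the improvable states does not give a polynomial algorithm for any switching probability.

Some questions remain. Our bounds for Random-Edge differ by a factor $\log N$ in the exponent. For Random PI with $p=1/2$ the gap is much wider, because the proof of Theorem~\ref{thm:upper} needs all other states to stay put while one segment is replaced. Is Random PI subexponential on DMDPs? The upper bound also uses a common discount factor, through the fact that the coefficients in (\ref{eq:lasso}) depend only on the type. Does it extend to action-dependent discounts, where Dantzig's rule is still strongly polynomial \cite{PY15}?

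\end{document}
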